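\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\defn}{\medskip\noindent\textbf{Definition} }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}

\title{Stable isotopy, and coherence for braided monoidal 2-categories with duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify surfaces in 4-manifolds up to the addition of unknotted handles, and deduce a coherence theorem for braided monoidal 2-categories with duals. We show that topologically isotopic surfaces are always stably smoothly isotopic, and that every invariant of knotted surfaces coming from a semisimple braided monoidal 2-category is a homotopy invariant. For knotted surfaces of a given genus whose groups have finite commutator subgroup, these invariants detect exactly the stable isotopy class.
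\end{abstract}

\section{Introduction}

Braided monoidal categories with duals produce invariants of links. The best known of these, the Jones polynomial among them, come from categories that are semisimple. Braided monoidal 2-categories were introduced by Kapranov and Voevodsky \cite{kv} and developed by Baez and Neuchl \cite{bn} and Crans \cite{cr}. Much of the interest in them comes from the hope of repeating this success one dimension higher, for surfaces in 4-space \cite{cf,bd}.

Without duals, the coherence theory of these structures is well understood. Gurski \cite{gu} proved that parallel 2-cells in a free braided monoidal bicategory are equal. His proof interprets the 2-cells as unbranched surface braids, and so reduces the question to the homotopy groups of configuration spaces. The symmetric case is due to Gurski and Osorno \cite{go}, and Stenzel \cite{st} has identified these structures with algebras over the little cubes operads. Duals change the problem completely. Baez and Langford \cite{bl}, using the movie moves of Carter, Rieger and Saito \cite{crs}, showed that the 2-cells of the free braided monoidal 2-category with duals on an unframed self-dual object are smooth isotopy classes of surfaces in the 4-cube. A coherence theorem in this setting must therefore classify knotted surfaces. Homotopy theory cannot do that, since there are surfaces in the 4-ball which are topologically but not smoothly isotopic \cite{hs}.

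This leaves two questions. How much of the free structure is still governed by homotopy theory? And how much of it can be seen by a semisimple 2-category? Both answers are controlled by a single 2-cell, the \emph{handle}, which is a flat sheet with an unknotted torus summed onto it. Two surfaces are called stably isotopic if they become isotopic after handles of this kind are added to each.

Our main result, Theorem \ref{main}, is that stable isotopy is a purely homotopy-theoretic relation. It applies to compact surfaces in any compact 4-manifold, with no assumption of orientability and no restriction on fundamental groups. For a closed, connected, oriented surface $F$ in the 4-sphere it takes the following form. Let $\pi$ be the knot group, $\mu$ a meridian, and $L$ the subgroup of longitudes. These data determine a 2-connected space
\[
Z = K(\pi,1)\cup \big(K(L,1)\times D^2\big),
\]
and the surface determines an element $[F]\in\pi_4 Z$. The quadruple $(\pi,L,\mu,[F])$ is a complete invariant of stable isotopy, and every element of $\pi_4Z$ occurs (Theorem \ref{sphere}). The group $\pi_4Z$ can be computed from group homology.

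One consequence is that topologically isotopic surfaces become smoothly isotopic after adding the same number of unknotted handles to each (Corollary \ref{exotic}). Baykur and Sunukjian \cite{bs} proved this when the complement has cyclic fundamental group. For general complements their theorem allows the handles to be knotted, and we know of no earlier proof that unknotted handles suffice. Cha and Kim \cite{ck} and Galvin \cite{ga} treat a different operation, in which the ambient manifold is stabilized by copies of $S^2\times S^2$.

Applied to the 4-cube, the main result is a coherence theorem: it says exactly when two parallel 2-cells of the free structure agree up to handles (Theorem \ref{coh}). We then show that the handle is invertible in every semisimple 2-category. Hence the invariants obtained from such 2-categories, which include all braided fusion 2-categories \cite{dr} with a suitable object, depend only on homotopy theory and cannot detect exotic surfaces (Theorem \ref{nogo}). By contrast, Khovanov homology does detect exotic surfaces \cite{hs}, and there the handle is nilpotent. In the other direction we construct enough semisimple braided monoidal 2-categories with duals to separate the stable classes whose groups have finite commutator subgroup (Theorem \ref{converse}). We do not prove such a converse for general groups, and we give no bound on the number of handles needed.

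Several earlier ideas enter. The statement of the classification is modeled on Kreck's stable classification of 4-manifolds \cite{kr}. The results on semisimplicity are analogues, in codimension two, of theorems of Reutter \cite{re} and Reutter and Schommer-Pries \cite{rs} on topological field theories. The class $[F]$ is a form of the quandle homotopy invariant of Fenn, Rourke and Sanderson \cite{frs} and Nosaka \cite{no}, which refines the cocycle invariants of \cite{cjkls}; what is new is that it is complete for stable isotopy. Kawauchi \cite{kaw} has studied stable equivalence of ribbon surfaces in terms of their groups. As in \cite{bs}, we compare two surfaces by cutting a cobordism between them at its middle level. The additional idea is to choose a cobordism that respects the fundamental groups of both ends. The classification of handles by Hosokawa, Kawauchi and Boyle \cite{hk,bo} then forces all of its handles to be unknotted.

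Section 2 collects the facts we need about handles, embedded cobordisms and 2-tangles. Section 3 introduces types and colorings, which record the homotopy theory of a surface, and shows how they behave when a handle is attached. Section 4 proves the classification and coherence theorems. Section 5 treats semisimple 2-categories.

Throughout, submanifolds are smooth, compact and neatly embedded. Isotopies are ambient, fix the boundary, and are smooth unless they are called topological. Monoidal 2-categories are $\mathbf{Gray}$-monoids.

\section{Background}

This section recalls standard results, in the form in which we use them. We fix a compact, connected, smooth 4-manifold $X$. Surfaces in $X$ need not be connected or orientable, and two surfaces with the same boundary are assumed to agree near it. For a submanifold of codimension two we write $\nu$ for the normal bundle, $D(\nu)$ for a closed tubular neighborhood, and $S(\nu)$ for its circle bundle. The \emph{exterior} $E$ is the closure of the complement of $D(\nu)$. A \emph{co-orientation} is an orientation of $\nu$.

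\subsection{Handles}

\defn A \emph{handle} on a surface $F$ is an embedded copy $h$ of $D^2\times I$ in the interior of $X$ which meets $F$ exactly in $D^2\times\partial I$. The surface $F+h$ is obtained by replacing these two discs with the tube $S^1\times I$. The \emph{cord} of $h$ is the part of the core $\{0\}\times I$ lying in $E$, which is a path with ends on $S(\nu)$. The handle \emph{matches} a co-orientation at one end with a co-orientation at the other if the two extend to a common co-orientation of the tube.

\begin{lem}[\cite{hk,bo,ka,jkrs}]\label{handles}
Let $\bh$ be a finite family of disjoint handles on $F$.
\begin{enumerate}
\item The isotopy class of $F+\bh$ depends only on the matchings and on the homotopy classes of the individual cords, as paths in $E$ with ends free to move in $S(\nu)$.
\item The fundamental group of the exterior of $F+\bh$ is the quotient of $\pi_1E$ in which, for each handle, the matched meridians at its two ends are identified along the cord.
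\item Any handle on $F+\bh$ can be isotoped off $\bh$, and so becomes a handle on $F$.
\end{enumerate}
\end{lem}

For the first statement, homotopic families of arcs in a 4-manifold are isotopic. A handle is an arc together with a field of 2-planes in its normal bundle of rank three. With the ends fixed there are $|\pi_1\mathbb{RP}^2|=2$ such fields, and they give the two matchings. The second statement is van Kampen's theorem. For the third, a handle is a neighborhood of its cocore $D^2\times\{1/2\}$, and a generic arc misses this disc.

\defn A handle is \emph{trivial} if its cord is homotopic to a path in $S(\nu)$ and its matching is transport along that path. Attaching it forms the connected sum of one component of $F$ with an unknotted torus. For a function $m\colon\pi_0F\to\mathbb{N}$, the \emph{stabilization} $F(m)$ is obtained by attaching $m(C)$ trivial handles to each component $C$. Two surfaces are \emph{stably isotopic} if they have isotopic stabilizations.

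\subsection{Embedded cobordisms}

A \emph{cobordism} from $F_0$ to $F_1$ is a 3-manifold $W\subset X\times I$ which meets $X\times\{j\}$ in $F_j$ and is a product near $\partial X\times I$. We use the rearrangement theorem of embedded Morse theory, which holds in codimension at least two \cite{pe,bp}; see also \cite{bs}.

\begin{prop}\label{morse}
After an isotopy, the height function on $W$ is Morse, its critical points of each index lie on one level, and these levels are ordered by index. Let $G_0$, $G$, $G_1$ be the level surfaces between indices $0$ and $1$, between $1$ and $2$, and between $2$ and $3$. Identify regular levels by isotopies. Then for $j=0,1$,
\begin{enumerate}
\item $G_j$ is the union of $F_j$ with the boundaries of disjoint 3-balls in $X\setminus F_j$;
\item $G=G_j+\bh_j$ for a family $\bh_j$ of disjoint handles; and
\item $W$ is a product between these levels, away from the balls and handles.
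\end{enumerate}
Each handle of $\bh_j$ has a \emph{membrane}. This is a disc in $X\times I$, with interior disjoint from $W$, bounded by the core of the handle and by an arc in $W$. That arc is parallel in $W$ to an arc along the tube.
\end{prop}

We also need one fact about topological isotopies. It is the uniqueness of normal bundles for locally flat surfaces in 4-manifolds \cite[Section 9.3]{fq}.

\begin{thm}[Freedman and Quinn]\label{fq}
If a topological isotopy of $X$ carries $F_0$ to $F_1$, then it can be chosen so that its final homeomorphism restricts to a fiberwise linear isometry $D(\nu_0)\to D(\nu_1)$.
\end{thm}

\subsection{The 2-category of 2-tangles}

Let $\cT$ be the 2-category of unframed, unoriented 2-tangles of \cite{bl}. Its objects are the tensor powers of a point $x$, and its 1-cells are represented by generic tangles in $I^3$. The 2-cells $f\Rightarrow g$ are the isotopy classes of surfaces in $I^4$ bounded by the link formed from $f$, $g$ and straight arcs joining their endpoints. In particular, the endomorphisms of the empty tangle are the isotopy classes of closed surfaces in $\mathbb{R}^4$, or equivalently in $S^4$. The dual $\alpha^*$ of a 2-cell is its reflection in the time coordinate.

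\begin{thm}[Baez and Langford, \cite{bl}]
The 2-category $\cT$ is the free braided monoidal 2-category with duals on an unframed self-dual object. In particular, every such object $a$ of a braided monoidal 2-category with duals $\cC$ determines a strict monoidal 2-functor $\cT\to\cC$ sending $x$ to $a$.
\end{thm}

We will need only a little of this structure. Write composition of 1-cells from right to left, and vertical composition of 2-cells with a dot. There is a cup $i\colon I\to x\otimes x$ and a cap $e\colon x\otimes x\to I$, and cusps give isomorphisms
\[
(x\otimes e)(i\otimes x)\cong 1_x\cong (e\otimes x)(x\otimes i).
\]
The saddle $\sigma\colon 1_{x\otimes x}\Rightarrow ie$ is the unit of an adjunction $e\dashv i$, and $\sigma^*$ is the counit of an adjunction $i\dashv e$. Finally, the \emph{handle} $H\colon 1_x\Rightarrow 1_x$ is the identity sheet with one trivial handle attached.

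\section{Types and colorings}

This section sets up the homotopy theory attached to a surface. We first define colorings, then single out the handles that are compatible with a coloring, and finally work out the case in which the target is built from groups.

\subsection{Types}

\defn A \emph{type} $\cZ=(A,B,\xi,p)$ consists of a connected space $A$, a space $B$, a Euclidean plane bundle $\xi$ over $B$, and a map $p\colon S(\xi)\to A$. All spaces are assumed to have the homotopy type of CW complexes. The \emph{realization} of $\cZ$ is $|\cZ|=A\cup_pD(\xi)$.

\defn A \emph{coloring} of a submanifold $G\subset Y$ of codimension two consists of a fiberwise isometry $\nu\to\xi$, covering a map $G\to B$, together with a map $E\to A$ that agrees with it on $S(\nu)$ by way of $p$. It defines a map $c\colon Y\to|\cZ|$. A coloring of a surface $F\subset X$ is a \emph{marking} if
\begin{itemize}
\item $\pi_1E\to\pi_1A$ is an isomorphism, and
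\item $F\to B$ is bijective on components and surjective on the fundamental group of each component.
\end{itemize}

Every surface has a \emph{tautological type} $(E,F,\nu,\text{inclusion})$. Its realization is $X$, and the identity map is a marking.

A \emph{deformation} of a coloring is a homotopy through colorings of the same submanifold. More generally, let $F_0$ and $F_1$ have the same boundary. Colorings of $F_0$ and $F_1$ are \emph{homotopic} if the associated maps $X\to|\cZ|$ are homotopic by a homotopy that restricts to a deformation on $\partial X$.

\begin{lem}\label{trans}
Every map $S^4\to|\cZ|$ is homotopic to a coloring of some surface. Homotopic colorings of $F_0$ and $F_1$ extend to a coloring of a cobordism from $F_0$ to $F_1$.
\end{lem}

\begin{proof}
This is the Pontryagin--Thom construction. On the preimage of the open disc bundle, a map to $|\cZ|$ is a section of the pullback of $\xi$. Perturb this section to be transverse to zero, leaving it unchanged on the boundary. Homotope it to a linear isometry on a tubular neighborhood of the zero set, and push the rest radially into $A$.
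\end{proof}

\subsection{Admissible handles}

\defn Let $c$ be a coloring of $F$, and let $h$ be a handle with cord $\gamma$. Then $h$ is \emph{admissible} if there is a path $\delta$ in $S(\xi)$, joining the images of the ends of $\gamma$, such that
\begin{itemize}
\item $c\gamma$ is homotopic to $p\delta$ in $A$, relative to the endpoints, and
\item the matching of $h$ is given by transporting orientations of $\xi$ along $\delta$.
\end{itemize}

Admissibility depends only on the coloring along the cord and at its ends. It is preserved by isotopies of $h$ and by deformations of $c$. A trivial handle is admissible for every coloring. Here are two further sources of admissible handles.

\begin{lem}\label{exist}
\begin{enumerate}
\item For a colored cobordism in the form of Proposition \ref{morse}, the handles of $\bh_j$ are admissible for the coloring of $G_j$.
\item Let $F$ be colored, and let $U\subset E$ be a connected open set such that $\pi_1U\to\pi_1A$ is onto. Let $y\in S(\nu)$ and $y'\in U\cap S(\nu)$ lie over the same component of $B$. Then any arc in $E$ from $y$ into $U$ can be prolonged within $U$ to the cord of an admissible handle ending at $y'$.
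\end{enumerate}
\end{lem}

\begin{proof}
For the first statement, the membrane gives a homotopy, in the exterior of $W$, from the cord to a path in the circle bundle of $W$. Let $\delta$ be the image of this path. The path runs parallel to the tube, so transport along it is the matching of the handle.

For the second, choose any $\delta$ from $c(y)$ to $c(y')$. Prolong the arc to $y'$ within $U$, and insert a loop in $U$ so that its image is homotopic to $p\delta$. Make it embedded by general position, and thicken it using the matching given by $\delta$.
\end{proof}

The next lemma is the reason for the definition of a marking.

\begin{lem}\label{trivial}
Every handle that is admissible for a marking is trivial. Hence, if $\bh$ is a family of disjoint admissible handles on a marked surface $F$, then $F+\bh$ is a stabilization of $F$.
\end{lem}

\begin{proof}
The map $S(\nu)\to S(\xi)$ is the pullback of $F\to B$ along a circle bundle. It is therefore also bijective on components and surjective on fundamental groups. So $\delta$ is homotopic to the image of a path $\delta'$ in $S(\nu)$ with the same ends as $\gamma$. The paths $\gamma$ and $\delta'$ become homotopic in $A$. Since $\pi_1E\to\pi_1A$ is injective, they are homotopic in $E$. Transport along $\delta'$ agrees with transport along $\delta$, which is the matching of the handle. Thus the handle is trivial. The last statement follows from Lemma \ref{handles}(1).
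\end{proof}

\begin{lem}\label{extend}
Let $h$ be admissible for a coloring $c$ of $F$. Then $F+h$ has a coloring $c'$ that is homotopic to $c$ and that agrees, outside a small neighborhood of $h$, with a deformation of $c$. If $c$ is a marking and $h$ is trivial, then $c'$ is a marking.
\end{lem}

\begin{proof}
Let $\Delta_0,\Delta_1\subset F$ be small discs around the ends of $h$. Let $N$ be the 4-ball formed from the parts of $D(\nu)$ over these discs and a neighborhood of the cord $\gamma$.

We first deform $c$ so that, on $N$, it factors through a single fiber of $D(\xi)$. Deform the bundle map so that each $\Delta_j$ lies over one point of $B$. Then drag $\Delta_1$ backwards along $\delta$, so that the two ends of $\gamma$ have the same image in $S(\xi)$. These deformations extend over the rest of $F$ and over $E$ by the homotopy extension property. Now $c\gamma$ is a null-homotopic loop in $A$, and we deform it to be constant. The space $N\cap E$ retracts onto the union of $\gamma$ with the circle bundles over $\Delta_0$ and $\Delta_1$. So after one more deformation, $c|_N$ factors through a map $\varphi\colon N\to D^2$, where $D^2$ is one fiber of $D(\xi)$ and $N\cap E$ is sent to $S^1$.

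The map $\varphi$ co-orients $\Delta_0$ and $\Delta_1$. By the second condition of admissibility, these co-orientations extend over the annulus $\Sigma=(F+h)\cap N$. By Alexander duality, the exterior of $\Sigma$ in $N$ has a class in $H^1(-;\Z)$ taking the value one on each positive meridian. On the exterior of the link $\partial\Sigma\subset\partial N$ this class is represented by $\varphi$, because meridians generate the homology of a link exterior. Hence $\varphi|_{\partial N}$ extends to a circle-valued map on the exterior of $\Sigma$. This extension has degree one on the normal circles of $\Sigma$, so we may deform it to be an isometry on each of them. Extend it radially over the normal discs to obtain $\varphi'\colon N\to D^2$.

Replacing $\varphi$ by $\varphi'$ gives $c'$. The two maps are homotopic relative to $\partial N$ because $D^2$ is convex. Finally, a trivial handle changes neither the components of the surface nor, by Lemma \ref{handles}(2), the fundamental group of the exterior. The loops of $F$ and of $E$ can be represented outside $N$, so $c'$ is a marking if $c$ is.
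\end{proof}

\subsection{Types built from groups}

\defn A \emph{triple} $\cP=(\pi,L,\mu)$ consists of a group $\pi$ with infinite cyclic abelianization, an element $\mu$ that normally generates $\pi$, and a subgroup $L$ of the commutator subgroup $\pi'$ that commutes with $\mu$. A \emph{homomorphism} of triples is a group homomorphism that preserves $\mu$ and maps $L$ into $L$. A triple is \emph{finite} if $\pi'$ is finite.

\medskip
We write $P=L\times\langle\mu\rangle\subset\pi$. Let $K(-)$ be a functorial model for $K(-,1)$. The type of a triple is
\[
\cZ(\cP)=\big(K(\pi),\,K(L),\,K(L)\times\mathbb{R}^2,\,p\big),
\]
where $p\colon K(L)\times S^1\simeq K(P)\to K(\pi)$ is induced by the inclusion. Its realization $Z(\cP)$ is functorial in $\cP$. It is simply connected by van Kampen's theorem.

A closed, connected, oriented surface $F\subset S^4$ has a triple $\cP(F)$. Choose a base point on $S(\nu)$, let $\pi=\pi_1E$, let $\mu$ be the positive meridian, and let $L$ be the intersection of $\pi'$ with the image of $\pi_1S(\nu)$. Then $P$ is the whole image of $\pi_1S(\nu)$.

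\begin{lem}\label{aspherical}
Let $G\subset Y$ have codimension two and connected exterior, and let $y\in E$. Let $\mathrm{Col}(G)$ be the space of colorings of type $\cZ(\cP)$ that send $y$ to the base point of $K(\pi)$.
\begin{enumerate}
\item The components of $\mathrm{Col}(G)$ are weakly contractible. If $\cP$ is finite and $Y$ is $S^3$, $I^4$ or $S^4$, there are finitely many of them.
\item Let $F\subset S^4$ be closed, connected and oriented. Every homomorphism $\phi\colon\cP(F)\to\cP$ is induced by a coloring that preserves co-orientations, and this coloring is unique up to deformation. Every coloring that preserves co-orientations arises in this way, and it is a marking if and only if $\phi$ is an isomorphism.
\item For finite $\cP$, the components of $\mathrm{Col}(F)$ that preserve co-orientations are indexed by pairs consisting of such a $\phi$ and an element of $\pi/P$.
\end{enumerate}
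\end{lem}

\begin{proof}
A fiberwise isometry $\nu\to\xi$ is a section of a bundle over $G$ with fiber $K(L)\times O(2)$. Since $K(L)$ is aspherical, this fiber is weakly equivalent to the space of loops in $K(P)$ representing $\mu^{\pm1}$. So up to weak equivalence a coloring is a map $E\to K(\pi)$, together with a lift of its restriction to $S(\nu)$ along the covering $K(P)\to K(\pi)$, such that meridians go to $\mu^{\pm1}$.

The space of based maps $E\to K(\pi)$ is weakly equivalent to the set $\mathrm{Hom}(\pi_1E,\pi)$, and the lifts of a given map form a set. This proves that the components are weakly contractible. In the three listed manifolds $\pi_1E$ is generated by finitely many meridians. For finite $\cP$ the element $\mu$ has finitely many conjugates and the covering is finite, so there are finitely many components.

For $F$, take $y\in S(\nu)$. A lift is determined by its value at $y$, which is a point of the fiber $\pi/P$. Taking this point as base point of $K(P)$, the remaining datum is a homomorphism $\pi_1E\to\pi$ that preserves $\mu$ and $P$. Since $L=P\cap\pi'$, this is a homomorphism of triples. The image of $\pi_1F$ in $\pi_1K(L)$ is $\phi(L(F))$, which gives the criterion for a marking.
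\end{proof}

\defn The \emph{fundamental class} $[F]\in\pi_4Z(\cP(F))$ is the homotopy class of the coloring that induces the identity of $\cP(F)$.

\medskip
By naturality, the coloring that induces $\phi$ has homotopy class $\phi_*[F]$.

\section{Stable classification}

This section contains the main theorem. We prove it for surfaces in an arbitrary 4-manifold, make it explicit in the 4-sphere, and then read it as a statement about the free braided monoidal 2-category with duals.

\subsection{Surfaces in 4-manifolds}

\begin{thm}[Stable classification]\label{main}
Two surfaces $F_0,F_1\subset X$ with the same boundary are stably isotopic if and only if they have homotopic markings of some common type. In that case the stable isotopy can be chosen to pair the components that lie over the same component of $B$. If $\xi$ is oriented, it can also be chosen to preserve the induced co-orientations.
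\end{thm}

\begin{proof}
Suppose that $c_0$ and $c_1$ are homotopic markings. By Lemma \ref{trans} they extend to a colored cobordism, which we put in the form of Proposition \ref{morse}. Thus
\[
G=G_0+\bh_0=G_1+\bh_1,
\]
and these handles are admissible by Lemma \ref{exist}(1).

We first deal with the spheres in $G_j\setminus F_j$. Let $U$ be the complement of the 3-balls in the exterior of $G_j$. On $U$ the coloring is a deformation of $c_j$, so $\pi_1U\to\pi_1A$ is onto. Moreover $F_j$ meets every component of $B$. By Lemma \ref{exist}(2), each sphere can be joined to $F_j$ by an admissible handle that leaves it along the outward normal of its ball and otherwise misses all the balls. Call this family $\bk_j$. By general position we may take its members disjoint from each other and from $\bh_j$. They are then handles on $G$. They are still admissible there, because the cobordism is a product near them. Put
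\[
G^+=G+\bk_0+\bk_1 .
\]
By Lemma \ref{handles}(1), the isotopy class of $G^+$ does not depend on how the two families are made disjoint.

We claim that $G^+$ is isotopic to a stabilization of $F_0$. By Lemma \ref{handles}(3) we may isotope $\bk_1$ off $\bh_0$, and also off $\bk_0$. It then consists of admissible handles on $G_0$, and
\[
G^+=F'+\bh_0+\bk_1,\qquad\text{where } F'=G_0+\bk_0 .
\]
Each 3-ball, together with its handle in $\bk_0$, is a 3-ball meeting $F_0$ in a disc. So $F'$ is isotopic to $F_0$, by an isotopy supported in 4-ball neighborhoods of these enlarged balls.

Lemma \ref{extend} gives a coloring $c'$ of $F'$, for which the handles of $\bh_0$ and $\bk_1$ remain admissible. Outside the 4-balls, $F'$ coincides with $F_0$ and $c'$ is a deformation of $c_0$. Each 4-ball meets both $F'$ and $F_0$ in an unknotted disc. Removing the 4-balls therefore does not change the fundamental group of either exterior, and it only punctures the two surfaces. Since $c_0$ is a marking, so is $c'$. Lemma \ref{trivial} now shows that $G^+$ is a stabilization of $F'$, which proves the claim.

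By symmetry, $G^+$ is also isotopic to a stabilization of $F_1$. Admissible handles join points that lie over the same component of $B$. When $\xi$ is oriented, they also respect the induced co-orientations. This gives the last two statements.

Conversely, suppose that a surface $F^+$ is isotopic to a stabilization of each $F_j$. Apply Lemma \ref{extend} to the tautological marking of $F_j$, and compose with the isotopy. This gives a marking $d_j\colon X\to X$ of $F^+$, in the tautological type of $F_j$, which is homotopic to the identity. Let $\cZ$ be the double mapping cylinder of $d_0$ and $d_1$, so that
\[
A=E_0\cup(E^+\times I)\cup E_1,\qquad B=F_0\cup(F^+\times I)\cup F_1,
\]
with the plane bundles glued by the bundle maps of the $d_j$. By van Kampen's theorem, the two end inclusions $\iota_j\colon X\to|\cZ|$ are markings of the $F_j$. They are homotopic, since $\iota_0\simeq\iota_0d_0\simeq\iota_1d_1\simeq\iota_1$.
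\end{proof}

The type in this theorem can be chosen canonically, using only fundamental groups. Given $F$, let $A=K(\pi_1E)$ and
\[
M=\mathrm{Map}(S^1,A)\times_{O(2)}EO(2).
\]
The space $M$ carries a plane bundle, whose circle bundle maps to $A$ by evaluation. The map $S(\nu)\to E\to A$ is classified by a map $F\to M$. Factor this as $F\to B\to M$, where $B\to M$ is a covering and $F\to B$ is bijective on components and onto on fundamental groups. We obtain a type, the \emph{1-type} of $F$, together with a marking $c_F$.

\begin{prop}
A surface $F'$ with the same boundary as $F$ is stably isotopic to $F$ if and only if it has a marking, in the 1-type of $F$, that is homotopic to $c_F$.
\end{prop}

\begin{proof}
Let $c$ and $c'$ be homotopic markings of $F$ and $F'$ in some type $(A',B',\xi',p')$. Choose a map $A'\to A$ inverse on fundamental groups to $c$. The composite $S(\xi')\to A$ is classified by a map $B'\to M$, whose restriction to $F$ is homotopic to the map above. Since $F\to B'$ is bijective on components and onto on fundamental groups, $B'\to M$ lifts to $B$ compatibly with $F\to B$. The resulting map of types carries $c$ to a deformation of $c_F$, and carries $c'$ to a marking. Now apply Theorem \ref{main}.
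\end{proof}

\begin{cor}[Exotic surfaces are stably isotopic]\label{exotic}
Let $F_0$ and $F_1$ be topologically isotopic surfaces in $X$. Then they become smoothly isotopic after the same number of trivial handles is attached to corresponding components.
\end{cor}

\begin{proof}
Choose the final homeomorphism of the isotopy as in Theorem \ref{fq}. It is a marking of $F_0$ in the tautological type of $F_1$, and it is homotopic to the identity relative to $\partial X$. So Theorem \ref{main} applies. Corresponding components are homeomorphic, so comparing Euler characteristics shows that they receive the same number of handles.
\end{proof}

\subsection{Surfaces in the 4-sphere}

Here a \emph{surface-knot} is a closed, connected, oriented surface in $S^4$, and isotopies preserve orientations. Call a triple \emph{geometric} if it is isomorphic to the triple of some surface-knot.

\begin{thm}[Stable classification of surface-knots]\label{sphere}
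The assignment $F\mapsto(\cP(F),[F])$ is a bijection from stable isotopy classes of surface-knots to isomorphism classes of pairs $(\cP,z)$, where $\cP$ is a geometric triple and $z\in\pi_4Z(\cP)$.
\end{thm}

\begin{proof}
By Lemma \ref{extend}, a stabilization of $F$ has a marking of type $\cZ(\cP(F))$ in the class $[F]$. By Lemma \ref{aspherical}(2), its invariant is therefore isomorphic to that of $F$, and the assignment is well defined. An isomorphism between the invariants of two surface-knots gives homotopic markings of a common type. So the assignment is injective by Theorem \ref{main}.

For surjectivity, let $\cP=\cP(F)$ and $z\in\pi_4Z(\cP)$. By Lemma \ref{trans}, the class $z-[F]$ is represented by a coloring of some closed surface $G$, possibly disconnected. Place $F$ and $G$ in disjoint 4-balls, and deform both colorings to be constant outside these balls. Together they color $F\sqcup G$, and this coloring has class $z$. The group of the exterior is the free product of $\pi$ with the group of $G$.

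Choose finitely many arcs from $G$ to a base point between the balls, so that the associated meridians generate the group of $G$ and every component of $G$ is used. By Lemma \ref{exist}(2), these arcs can be prolonged, in the complement of the ball containing $G$, to the cords of admissible handles ending on $F$. Attaching the handles gives a connected surface $F'$. By Lemma \ref{extend} it has a coloring of class $z$, and we orient it by this coloring.

By Lemma \ref{handles}(2), each chosen meridian of $G$ is now equal to an element of $\pi$. So $\pi$ maps onto the group of $F'$. The composite of this map with the one induced by the coloring is the identity of $\pi$, and hence both are isomorphisms. The loops of $F$ survive in $F'$ and map onto $L$. Thus the coloring is a marking, and $(\cP(F'),[F'])\cong(\cP,z)$.
\end{proof}

The group in which the fundamental class lies is determined, up to an extension, by homology. In the next statement homology has integer coefficients.

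\begin{prop}\label{compute}
Let $\cP=(\pi,L,\mu)$ be geometric and let $Z=Z(\cP)$. Then $Z$ is 2-connected, and there are exact sequences
\[
H_5Z\to H_3Z\otimes\Z/2\to\pi_4Z\to H_4Z\to0,
\]
\[
\cdots\to H_{q-1}L\xrightarrow{\ \times\mu\ }H_q\pi\to H_qZ\to H_{q-2}L\xrightarrow{\ \times\mu\ }H_{q-1}\pi\to\cdots .
\]
\end{prop}

\begin{proof}
The second sequence is that of the pair $(Z,K(\pi))$. The map $H_0L\to H_1\pi$ is an isomorphism. Let $E$ be the exterior of a surface-knot $F$ with triple $\cP$. Then $H_2E$ maps onto $H_2\pi$, and by Alexander duality it is generated by products of a curve on $F$ with a meridian. So $H_1L\to H_2\pi$ is onto, and $H_2Z=0$. As $Z$ is simply connected, it is 2-connected. The first sequence is then Whitehead's \cite{wh}.
\end{proof}

For example, a knotted sphere has $L=1$. If also $H_3\pi=H_4\pi=0$, as happens when $\pi$ has cohomological dimension at most two, then $\pi_4Z=0$. The stable class of the sphere is then determined by $(\pi,\mu)$.

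As a second example, let $\pi=\Z/3\rtimes\Z$ be the group of the 2-twist-spun trefoil. It underlies a unique triple up to isomorphism, and $L=1$. The Wang sequence gives $H_3\pi\cong H_4\pi\cong\Z/3$, so $\pi_4Z\cong\Z/3$. The only nontrivial automorphism of the triple is conjugation by $\mu$, which acts trivially on homology. Thus there are exactly three stable classes of surface-knots with this group.

\subsection{Coherence}

\defn Parallel 2-cells $\alpha,\beta$ of $\cT$ are \emph{equal up to handles} if there are a bijection between their components and a function $m$ on these components such that $\alpha(m)$ and $\beta(m)$ are isotopic, by an isotopy inducing the bijection.

\begin{thm}[Coherence for braided monoidal 2-categories with duals]\label{coh}
Two parallel 2-cells in the free braided monoidal 2-category with duals on an unframed self-dual object are equal up to handles if and only if they have homotopic markings of a common type, under which corresponding components have the same Euler characteristic. In particular, this holds if they are topologically isotopic.
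\end{thm}

\begin{proof}
Apply Theorem \ref{main} and Corollary \ref{exotic} with $X=I^4$. A trivial handle lowers the Euler characteristic of its component by two. So corresponding components receive the same number of handles exactly when their Euler characteristics agree.
\end{proof}

\section{Semisimplicity}

This section determines what semisimple 2-categories can see of a knotted surface. We first show that they do not distinguish 2-cells that are equal up to handles. We then construct examples which show that this is sharp for finite triples.

\defn A monoidal 2-category is \emph{linear} over a field $k$ if its hom-categories are $k$-linear and all composition and tensoring operations are linear in each 2-cell. It is \emph{semisimple} if, for every finite family $f_1,\dots,f_n$ of parallel 1-cells, the algebra $\bigoplus_{r,s}\mathrm{Hom}(f_r,f_s)$ is finite-dimensional and semisimple.

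\medskip
This holds whenever the hom-categories are semisimple abelian categories with finite-dimensional spaces of morphisms. So it covers the 2-vector spaces of \cite{kv} and the fusion 2-categories of \cite{dr}. We make no assumption on the characteristic of $k$ or on the number of simple objects.

\begin{lem}\label{invertible}
Let $\cC$ be semisimple and let $\Phi\colon\cT\to\cC$ be a strict monoidal 2-functor. Then $\Phi(H)$ is invertible.
\end{lem}

\begin{proof}
Put $a=\Phi(x)$, and use the same names for cells of $\cT$ and their images. The cusp isomorphisms show that the functor
\[
\cC(a,a)\to\cC(I,a\otimes a),\qquad u\mapsto(u\otimes a)\,i
\]
is an equivalence, with inverse $v\mapsto(a\otimes e)(v\otimes a)$. Hence $r\mapsto(r\otimes a)i$ is an isomorphism of algebras $\mathrm{End}(1_a)\to\mathrm{End}(i)$.

The adjunction $e\dashv i$ gives a bijection $\mathrm{Hom}(1_{a\otimes a},ie)\to\mathrm{End}(i)$. It sends $\sigma\cdot s$ to $si$ for every $s\in\mathrm{End}(1_{a\otimes a})$. So every 2-cell $1_{a\otimes a}\Rightarrow ie$ has the form $\sigma\cdot(r\otimes a)$ with $r\in\mathrm{End}(1_a)$.

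A semisimple algebra is von Neumann regular, so there is a 2-cell $\gamma\colon1_{a\otimes a}\Rightarrow ie$ with $\sigma^*\cdot\gamma\cdot\sigma^*=\sigma^*$. Write $\gamma=\sigma\cdot(r\otimes a)$ and $t=\sigma^*\cdot\sigma$. Then
\[
t\cdot(r\otimes a)\cdot\sigma^*=\sigma^*.
\]
Whisker this equation with $i$. By the triangle identity for $i\dashv e$, the 2-cell $\sigma^*i$ has a right inverse. Cancelling it gives $ti\cdot(r\otimes a)i=1_i$.

In $\cT$, the 2-cell $t$ consists of two parallel sheets joined by a tube. Thus $ti$ is the identity surface of the cup, with a handle joining its two arms. The cord can be slid across the bend of the cup, and the resulting surface is orientable, so this handle is trivial. Therefore $ti=(H\otimes x)i$. It follows that $H\cdot r=1$ in the commutative algebra $\mathrm{End}(1_a)$.
\end{proof}

\begin{thm}[Semisimple invariants are homotopy invariants]\label{nogo}
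Let $\cC$ be semisimple and let $\Phi\colon\cT\to\cC$ be a strict monoidal 2-functor. Then $\Phi(\alpha)=\Phi(\beta)$ whenever $\alpha$ and $\beta$ satisfy the condition of Theorem \ref{coh}. In particular:
\begin{enumerate}
\item $\Phi$ takes the same value on topologically isotopic 2-tangles; and
\item the value of $\Phi$ on a surface-knot $F$ depends only on its genus and on the isomorphism class of $(\cP(F),[F])$.
\end{enumerate}
\end{thm}

\begin{proof}
The element $\Phi(H)$ is invertible in a finite-dimensional algebra. Hence there is a polynomial $q(y)=\sum_{j\ge1}q_jy^j$, without constant term, such that $q(\Phi(H))=1$.

Let $C$ be a component of a 2-tangle $\alpha$. Choose a generic time slice that meets $C$, and in it a short monotone strand of $C$. Inserting $H^j$ on this strand produces $\alpha$ with $j$ trivial handles on $C$. The insertion is carried out by tensoring and composing with fixed cells, so its image under $\Phi$ is linear in $\Phi(H^j)$. Therefore
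\[
\Phi(\alpha)=\sum_{j\ge1}q_j\,\Phi\big(\alpha\text{ with $j$ trivial handles on }C\big).
\]
Apply this identity $n$ times to each component. We obtain
\[
\Phi(\alpha)=\sum_m\lambda_m\,\Phi(\alpha(m)),
\]
where the $\lambda_m$ are the coefficients of $\prod_Cq(y_C)^n$. Every $m$ that occurs has $m(C)\ge n$ for all $C$. The same formula holds for $\beta$, with the same coefficients. By Theorem \ref{coh}, if $n$ is large then $\alpha(m)=\beta(m)$ for all of these $m$. Hence $\Phi(\alpha)=\Phi(\beta)$. The two special cases follow from Corollary \ref{exotic} and Theorem \ref{sphere}.
\end{proof}

We turn to the converse. Let $\cP$ be a finite triple, and let $\chi\colon\pi_4Z(\cP)\to U(1)$ be a character. For any closed surface $F\subset S^4$ define
\[
\tau(F)=\sum_{c\in\pi_0\mathrm{Col}(F)}\chi([c]),
\]
where $[c]$ is the homotopy class of the map $c\colon S^4\to Z(\cP)$. The sum is finite by Lemma \ref{aspherical}. It is an isotopy invariant of the unoriented surface. We turn it into a 2-category by the universal construction of \cite{bhmv}.

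\begin{prop}\label{construct}
There are a semisimple braided monoidal 2-category with duals $\cC$, linear over $\mathbb{C}$, and a structure-preserving 2-functor $\Phi\colon\cT\to\cC$, such that $\mathrm{End}(1_I)=\mathbb{C}$ and $\Phi(F)=\tau(F)$ for every closed surface $F$.
\end{prop}

\begin{proof}
Let $\mathbb{C}\cT$ have the objects and 1-cells of $\cT$, and linear combinations of its 2-cells. For $\alpha,\beta\colon f\Rightarrow g$, glue two copies of $I^4$ along their boundary, the second with reversed orientation. This produces a closed surface $\alpha\cup\bar\beta$ in $S^4$. Put $\langle\alpha,\beta\rangle=\tau(\alpha\cup\bar\beta)$, and extend sesquilinearly.

We first show that this form is positive semidefinite and has finite rank. Let $\Lambda\subset\partial I^4$ be the common boundary link, and take the base point in $\partial I^4$. The restriction maps from $\mathrm{Col}(\alpha)$ and $\mathrm{Col}(\beta)$ to $\mathrm{Col}(\Lambda)$ are fibrations, and their fiber product is $\mathrm{Col}(\alpha\cup\bar\beta)$. Choose a coloring $c_s$ in each component $s$ of $\mathrm{Col}(\Lambda)$. As $s$ is weakly contractible, the components of $\mathrm{Col}(\alpha)$ over $s$ correspond to the components of the fiber over $c_s$.

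The homotopy classes of extensions of the map $c_s$ to $I^4$, if there are any, form a torsor for $\pi_4Z(\cP)$. Choose an origin in this torsor. Then each component $c$ of $\mathrm{Col}(\alpha)$ over $s$ determines an element $\theta(c)\in\pi_4Z(\cP)$, and gluing $c$ to $c'$ gives the class $\theta(c)-\theta(c')$. Setting $v_s(\alpha)=\sum_c\chi(\theta(c))$, we find
\[
\langle\alpha,\beta\rangle=\sum_s v_s(\alpha)\,\overline{v_s(\beta)} .
\]
There are finitely many $s$, so the form is as claimed.

Next we show that the null vectors are preserved by all the operations. Suppose $\alpha'$ is obtained by composing or tensoring $\alpha$ with fixed cells. Then $\alpha$ occupies a small cube inside $\alpha'\cup\bar\beta$, and the complement of this cube is a 4-ball. So $\langle\alpha',\beta\rangle=\langle\alpha,\beta'\rangle$ for a 2-tangle $\beta'$ that does not depend on $\alpha$. Reflection reverses the sign of classes in $\pi_4$, so $\langle\alpha^*,\beta^*\rangle=\overline{\langle\alpha,\beta\rangle}$. Thus the antilinear extension of $*$ also preserves null vectors. Let $\cC$ be the quotient of $\mathbb{C}\cT$ by the null vectors. It inherits the braiding, the duals, and all of their axioms.

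For parallel 1-cells $f_1,\dots,f_n$, the algebra $\bigoplus_{r,s}\mathrm{Hom}(f_r,f_s)$ in $\cC$ is a finite-dimensional Hilbert space. An isotopy of the closed surface shows that $\langle\gamma\cdot\alpha,\beta\rangle=\langle\alpha,\gamma^*\cdot\beta\rangle$. So the algebra acts faithfully on itself as a $*$-algebra of operators, and is therefore semisimple.

Finally, when $\Lambda$ is empty there is only one $s$, and we may take $v_s=\tau$. Since $\tau(\emptyset)=1$, we get $\mathrm{End}(1_I)=\mathbb{C}$ and $\Phi(F)=\tau(F)$.
\end{proof}

\begin{thm}[Semisimple invariants detect stable isotopy]\label{converse}
Let $F_0$ and $F_1$ be surface-knots of the same genus whose groups have finite commutator subgroup. The following are equivalent.
\begin{enumerate}
\item $F_0$ and $F_1$ are stably isotopic as unoriented surfaces.
\item $\Phi(F_0)=\Phi(F_1)$ for every strict monoidal 2-functor $\Phi$ from $\cT$ to a semisimple braided monoidal 2-category with duals.
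\end{enumerate}
\end{thm}

\begin{proof}
The first statement implies the second by Theorem \ref{nogo}. For the other direction we count homomorphisms, following a method of Lov\'asz \cite{lo}.

For a finite triple $\cP$ and $z\in\pi_4Z(\cP)$, let $n_F(\cP,z)$ be the number of pairs $(F',\phi)$ in which $F'$ is $F$ with one of its two orientations and $\phi\colon\cP(F')\to\cP$ satisfies $\phi_*[F']=z$. Let $s_F(\cP,z)$ count those pairs for which $\phi$ is onto, on both $\pi$ and $L$. By Lemma \ref{aspherical}(3),
\[
\tau(F)=[\pi:P]\sum_z n_F(\cP,z)\,\chi(z).
\]
The characters of an abelian group separate its finitely supported functions. So the second statement, together with Proposition \ref{construct}, gives $n_{F_0}=n_{F_1}$.

Sorting homomorphisms by their images gives
\[
n_F(\cP,z)=\sum_{\cP'\subset\cP}\ \sum_{z'\mapsto z}s_F(\cP',z').
\]
Here $\cP'$ runs over the finitely many subtriples of $\cP$, and $z'$ over the elements of $\pi_4Z(\cP')$ that map to $z$. Induction on $|\pi'|+|L|$ now shows that $s_{F_0}=s_{F_1}$.

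The identity shows that $s_{F_0}(\cP(F_0),[F_0])>0$. So for some orientation $F_1'$ of $F_1$ there is a surjection $\phi\colon\cP(F_1')\to\cP(F_0)$ with $\phi_*[F_1']=[F_0]$. By symmetry there is also a surjection of groups in the other direction. The two finite commutator subgroups therefore have the same order, and $\phi$ is an isomorphism. By Theorem \ref{sphere}, $F_1'$ is stably isotopic to $F_0$.
\end{proof}

\end{document}
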